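\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\ssec}{\subsection}
\nc{\step}[1]{\medskip\noindent{\bf Step #1.}}
\nc{\BC}{\mathbb C}\nc{\BZ}{\mathbb Z}\nc{\BW}{\mathbb W}
\nc{\BV}{\mathbb V}\nc{\BT}{\mathbb T}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fn}{\mathfrak n}
\nc{\hg}{\widehat{\mathfrak g}}\nc{\cg}{\check{\mathfrak g}}
\nc{\cb}{\check{\mathfrak b}}\nc{\cn}{\check{\mathfrak n}}
\nc{\cG}{\check G}\nc{\cB}{\check B}\nc{\cN}{\check N}
\nc{\crho}{{\check\rho}}\nc{\cLa}{\check\Lambda}
\nc{\CO}{\mathcal O}\nc{\CL}{\mathcal L}\nc{\CE}{\mathcal E}
\nc{\CK}{\mathcal K}\nc{\CP}{\mathcal P}\nc{\CT}{\mathcal T}
\nc{\CM}{\mathcal M}\nc{\CS}{\mathcal S}
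\nc{\bO}{\mathbf O}\nc{\Ogr}{\mathbf O^{\mathrm{gr}}}
\nc{\sF}{\mathsf F}\nc{\sG}{\mathsf G}\nc{\sN}{\mathsf N}\nc{\sa}{\mathsf a}
\nc{\Hom}{\on{Hom}}\nc{\Ext}{\on{Ext}}\nc{\End}{\on{End}}
\nc{\Spec}{\on{Spec}}\nc{\Fun}{\on{Fun}}\nc{\QCoh}{\on{QCoh}}
\nc{\Fl}{\on{Fl}}\nc{\Conn}{\on{Conn}}\nc{\MT}{\on{MT}}\nc{\ch}{\on{ch}}
\nc{\ad}{\on{ad}}\nc{\gr}{{\mathrm{gr}}}\nc{\fin}{{\mathrm{fin}}}
\nc{\ppart}{(\!(t)\!)}\nc{\la}{\lambda}\nc{\La}{\Lambda}\nc{\al}{\alpha}
\nc{\pr}[2]{\langle #1,#2\rangle}\nc{\vac}{|0\rangle}

\begin{document}

\title{Wakimoto modules and Miura opers with regular singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Iwahori-monodromic modules over an affine Kac-Moody algebra
at the critical level whose central characters are opers with a regular
singularity and a given residue. We show that their derived category is
equivalent to that of quasi-coherent sheaves on a scheme of Miura opers,
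in such a way that the Wakimoto functor becomes a direct image functor.
The residue is arbitrary: it may be singular or non-integral. We deduce
an irreducibility criterion for Wakimoto modules, and Wakimoto
resolutions of all Weyl modules.
\end{abstract}

\maketitle

\section*{Introduction}

At the critical level, the Wakimoto modules of \cite{Wak,FF1} are
parametrized by connections on a torus bundle over the punctured disc.
Once the central character is fixed, the space of parameters falls into
pieces, which are the strata of a single projective variety. Frenkel and
Gaitsgory proposed that these pieces should be glued on the side of
representations as well, so that Wakimoto modules become the points of
that variety. In this paper we carry this out for all central characters
with a regular singularity.

\ssec{}

Let $\fg$ be a simple Lie algebra and $\cg$ its Langlands dual. By
\cite{FF2}, the center of the completed enveloping algebra of $\hg$ at
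the critical level is the algebra of functions on $\cg$-opers on the
punctured disc. According to Conjecture 6.1.1 of \cite{FG1}, the derived
category of Iwahori-monodromic modules supported over opers with a
{\it nilpotent} singularity is equivalent to that of quasi-coherent
sheaves on the scheme of nilpotent Miura opers. The equivalence is
expected to take Wakimoto modules to skyscraper sheaves; see Sect.~6.1 of
{\it loc.\ cit.} and \cite{F3}.

The main theorem of \cite{FG2} confirms this expectation over {\it
regular} opers, where the relevant variety is the flag variety of the
dual group. It concerns a functor $\sG$, which is not an equivalence,
from sheaves on the flag variety to $\hg$-modules. The theorem says that
on the formal neighborhood of each Schubert cell $\sG$ is the Wakimoto
functor, up to a twist.

An equivalence in the nilpotent case was subsequently constructed in
\cite{FG3}, using \cite{Bez}, and its t-structure was described in
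\cite{BL}. Its compatibility with Wakimoto modules is explicitly left
open in the introduction to \cite{FG3}. Recently Nam \cite{Nam} obtained
a spectral description of the Iwahori-equivariant category, compatible
with factorization. There the weights are integral and the monodromy is
unipotent, and the main theorems do not address the Wakimoto functor.

\ssec{}

Fix {\it any} weight $\la\in\fh^*$. Let $\Spec(A)$ be the scheme of opers
with a regular singularity and residue $\varpi=W(-\la-\rho)$. Let $\bO$
be the category of Iwahori-monodromic modules at the critical level on
which the center acts through $A$. Let $Y$ be the scheme of opers in
$\Spec(A)$ together with a Borel subgroup containing the monodromy.

The parameters of the Wakimoto modules that are supported over $\Spec(A)$
form an ind-scheme $\Conn_\varpi$. There is a map
$\iota:\Conn_\varpi\to Y$, which identifies $\Conn_\varpi$ with the
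disjoint union of the formal neighborhoods of the strata of $Y$. Our main
result, Theorem~\ref{main}, gives an equivalence
$$\sF:D^b(\bO)\overset{\sim}\longrightarrow D^b(\QCoh(Y)),\qquad
\text{such that}\qquad \sF\circ\BW\simeq\iota_*,$$
where $\BW:\QCoh(\Conn_\varpi)\to\bO$ is the Wakimoto functor.

For $\la=0$ the scheme $Y$ is that of nilpotent Miura opers, and we obtain
an equivalence with the property expected in \cite{FG1}. The functor $\sG$
of \cite{FG2} is the restriction of $\sF^{-1}$ to the part of $Y$ lying
over regular opers, up to a line bundle (Proposition~\ref{compare}). For
general $\la$ the equivalence itself appears to be new.

\medskip

We give two applications. First, a Wakimoto module whose parameter has at
most a simple pole is irreducible if and only if the monodromy of its oper
is a regular element of the dual group (Theorem~\ref{irred}). For
$\mathfrak{sl}_2$ the irreducible Wakimoto modules were classified by
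Adamovi\'c \cite{Ad}, who also allows poles of higher order. Second, the
Wakimoto resolution of the vacuum module found in \cite{FG2} extends to
all Weyl modules (Corollary~\ref{BGG}). A different resolution at the
critical level, by twisted Wakimoto modules, appears in \cite{AM}.

\ssec{}

The proof uses neither localization nor \cite{Bez}. We consider the
Drinfeld-Sokolov functors $\Psi_\nu$, twisted by strictly dominant
coweights $\nu$ as in \cite{FG1}, Sect.~18, and \cite{AFr}. The
exponentials of the Cartan currents of the BRST complex give explicit
natural transformations $\Psi_\nu\to\Psi_{\nu+\eta}$. On Wakimoto modules
they act as the generalized minors of a solution of the oper, and these
minors generate the homogeneous coordinate ring of $Y$ in large degrees.
A comparison of characters shows that there are no other transformations
and no other relations. Thus the $\Psi_\nu(M)$ assemble into a sheaf
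$\sF(M)$ on $Y$, and the compatibility with $\BW$ holds by construction.

Several of the ideas come from elsewhere. The use of homogeneous
coordinate rings and of the translations in the affine braid group follows
\cite{AB} and \cite{FG2}. The minors are a local version of the
polynomials of Mukhin and Varchenko \cite{MV}, see also \cite{F2}. The
interplay of twisting functors with Drinfeld-Sokolov reduction goes back
to \cite{Ar1} and \cite{FG1}. Producing a tilting bundle by wall-crossing
is modeled on \cite{BM}, and projective modules at the critical level were
studied in \cite{AFi}.

\medskip

Two limitations should be stated. We do not treat opers with irregular
singularities. Also, as in \cite{BL}, we use the derived category of the
abelian category $\bO$, whereas \cite{FG1,FG3} work inside the derived
category of all modules supported over nilpotent opers. We do not compare
these two categories, and we do not claim that $\sF$ is the particular
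equivalence constructed in \cite{FG3}.

\ssec{}

Section~\ref{geom} contains the geometry of $Y$. In Section~\ref{state} we
state the main theorem and the known results that we need. In
Section~\ref{twist} we construct projective generators of $\bO$ and an
action of the affine braid group. Section~\ref{DS} identifies the natural
transformations between the functors $\Psi_\nu$. The main theorem is proved
in Section~\ref{proof}, and the applications in Section~\ref{appl}.

\section{Miura opers with a regular singularity}\label{geom}

Let $\fg=\fn^-\oplus\fh\oplus\fn$ have rank $r$, simple roots $\al_i$ and
Weyl group $W$; we write $w\cdot\mu=w(\mu+\rho)-\rho$. Let $\cG$ be the
simply connected group with Lie algebra $\cg$, with opposite Borel
subgroups $\cB\supset\cN$ and $\cB^-$. Its Cartan subalgebra is $\fh^*$,
and its weight lattice is the coweight lattice $\cLa$ of $\fg$. Let
$\omega_i$ be the fundamental coweights and $\crho=\sum\omega_i$. For
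$\eta\in\cLa$ put $\eta_i=\pr{\al_i}\eta$; we write $\eta\gg0$ if all the
$\eta_i$ are sufficiently large.

For $\eta$ dominant, $V^\eta$ is the irreducible $\cG$-module with highest
weight vector $v_\eta$, and $\pi_\eta:V^\eta\to\BC$ is the coefficient of
$v_\eta$. Throughout, $\la\in\fh^*$ is fixed, $\xi=-\la-\rho$, and $\mu$
runs over $W\cdot\la$.

\ssec{Opers}

Let $p_{-1}=\sum\check f_i$, and let $p_1,\dots,p_r\in\cn$ be the standard
basis of the Kostant slice, of degrees $d_j$. An oper over $R\ppart$ is a
class of connections $\partial_t+p_{-1}+v(t)$, with $v\in\cb\otimes R\ppart$,
modulo $\cN(R\ppart)$. It has a unique representative
$$\nabla=\partial_t+\sa(t),\qquad \sa(t)=p_{-1}+\sum_j t^{-d_j-1}c_j(t)p_j.$$
It has a regular singularity if all $c_j\in R[[t]]$. Its residue is then
the image of $p_{-1}-\rho+\sum c_j(0)p_j$ in $\fh^*/W$. The opers with
residue $\varpi=W\xi$ form the spectrum of the polynomial algebra $A$ in
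the coefficients $c_{j,n}$, $n\geq1$. We put $\deg c_{j,n}=n$, so that
$\ch A=\prod_{n\geq1}(1-q^n)^{-r}$. Let $A_+$ be the augmentation ideal.

From now on $\nabla$ is the universal oper over $A$. Let $\cg_k$ be the
eigenspace of $\ad\xi$ with eigenvalue $k$. We will use Levelt's normal
form.

\begin{lem}\label{levelt}
There exist $g(t)=\sum g_kt^k\in\cG(A[[t]])$, with $g_k$ of degree $k$,
and a nilpotent element $\sN=\sum_{k\geq0}\sN_k$, with
$\sN_k\in A_k\otimes\cg_{-k}$, such that $\gamma(t)=t^\xi g(t)t^\rho$
satisfies
\begin{equation}\label{gauge}
\gamma\,\sa=\gamma'+t^{-1}\sN\gamma.
\end{equation}
\end{lem}

\begin{proof}
The gauge transformation $t^\rho$ takes $\nabla$ to
$\partial_t+t^{-1}(p_{-1}-\rho+\sum c_j(t)p_j)$. A constant $g_0$ brings
the residue to its Jordan form $\xi+\sN_0$. The transformation
$\exp(t^kX)$ adds $-(k+\ad(\xi+\sN_0))X$ to the coefficient of $t^{k-1}$,
and does not change the earlier coefficients. So we can successively move
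that coefficient into $A_k\otimes\cg_{-k}$; call it $\sN_k$. Finally,
$t^\xi$ takes the resulting connection to $\partial_t+t^{-1}\sN$.
\end{proof}

\ssec{The scheme $Y$}

An $R$-point of $\Fl=\cG/\cB^-$ is a system of invertible quotients
$\varphi_\eta:V^\eta\otimes R\to\CL^\eta$ satisfying the Pl\"ucker
relations. Put $\sigma=\exp(2\pi i\xi)$. The fixed locus $\Fl^\sigma$ is
smooth and projective, and $\sN$ defines a vector field along it. Let
$$Y\subset\Spec(A)\times\Fl^\sigma$$
be the zero scheme of this vector field. Up to the center of $\cG$, the
monodromy of $\nabla$ is $\sigma^{-1}\exp(-2\pi i\sN)$. So the points of
the fiber $Y_\chi$ over an oper $\chi$ are the Borel subgroups containing
its monodromy. For $\la=0$ we have $\Fl^\sigma=\Fl$, the element $\sN$
represents the nilpotent residue, and $Y$ is the scheme of nilpotent Miura
opers of \cite{FG1,FG3}.

Since $\sN$ involves finitely many variables, $Y=Y'\times\mathbb A^\infty$,
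where $Y'$ is projective over the polynomial ring $A'$ in the $c_{j,n}$
with $n\leq n_0$. Here $n_0$ is any sufficiently large number.

On $Y$ we have $\varphi_\eta\circ\sN=n_\eta\varphi_\eta$ for nilpotent
functions $n_\eta$, additive in $\eta$. Put $B_\eta=\Gamma(Y,\CL^\eta)$ and
$$y_\eta(t)=\varphi_\eta\bigl(\gamma(t)v_\eta\bigr)
=\sum_{c\in\BC}y_{\eta,c}\,t^c,\qquad y_{\eta,c}\in B_\eta.$$
The element $\sN$ has degree $0$ for the sum of the gradings by the degree
in $A$ and by $\ad\xi$. Hence $B_\eta$ is graded by $\BC$. We normalize the
grading so that $\varphi_\eta(v)$ has degree $e+\pr\eta\rho$ if $\xi v=ev$.
Then $y_{\eta,c}$ has degree $c$.

\ssec{Cartan connections}

The Miura transformation sends $b(t)=\sum b_mt^{-m-1}\in\fh^*\otimes R\ppart$
to the oper $\MT(b)$ represented by $\partial_t+p_{-1}-b(t)$. Let
$\Conn_\varpi$ be the ind-scheme of those $b$ for which $\MT(b)\in\Spec(A)$.

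Over a field, such a $b$ has at most a simple pole, since otherwise all the
basic invariant polynomials would vanish on its leading coefficient. The
residue of $\MT(b)$ is then $W(-b_0-\rho)$. Hence, for general $R$, the
$b_m$ with $m>0$ are nilpotent, and locally on $\Spec(R)$ so is $b_0-\mu$
for a unique $\mu\in W\cdot\la$. We can therefore form the invertible series
\begin{equation}\label{E}
E_\eta(t)=t^{-\pr\eta\mu}\exp\Bigl(\sum_{m\neq0}\pr\eta{b_m}\frac{t^{-m}}m\Bigr).
\end{equation}

Let $Y_\mu\subset Y$ be the locally closed subscheme on which, for all $i$,
we have $n_{\omega_i}=0$, the section $y_{\omega_i,c}$ is invertible for
$c=-\pr{\omega_i}\mu$, and it vanishes for $c\in-\pr{\omega_i}\mu-\BZ_{>0}$.
These are finitely many conditions. The following extends \cite{FG1},
Sect.~3.6.

\begin{prop}\label{strata}
The subschemes $Y_\mu$ form a partition of $Y$. There is a map
$\iota:\Conn_\varpi\to Y$ over $\Spec(A)$ which identifies $\Conn_\varpi$
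with the disjoint union of the formal neighborhoods of the $Y_\mu$, and
the affine space $\mu t^{-1}+\fh^*[[t]]$ with $Y_\mu$. The line bundles
$\iota^*\CL^\eta$ have compatible trivializations in which
$$\iota^*y_\eta(t)=E_\eta(t),\qquad \iota^*n_\eta=\pr\eta{\mu-b_0}.$$
\end{prop}

\begin{proof}
Let $x$ be an $R$-point of $Y$; we work locally on $\Spec(R)$. As $x$ is
fixed by $\sigma$, each $\phi_\eta=\varphi_\eta\circ\gamma(t)$ is a complex
power of $t$ times an $R\ppart$-linear map. So the $\phi_\eta$ define a
point of $\Fl(R\ppart)$. By \eqref{gauge},
\begin{equation}\label{horiz}
\phi_\eta'=\phi_\eta\circ(\sa-t^{-1}n_\eta),
\end{equation}
so this point is a horizontal reduction of $\nabla$ to $\cB^-$.

Call $x$ generic if the series $y_{\omega_i}(t)=\phi_{\omega_i}(v_{\omega_i})$
are invertible. A Laurent series is invertible if and only if, locally, it
has an invertible coefficient preceded only by nilpotent ones.

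If $R$ is a field, then $x$ is generic. Indeed, a gauge transformation from
$\cB(R\ppart)$ moves the reduction to some $w\cB^-$. The connection matrix
then lies in $\on{Ad}_w(\cb^-)$ and involves every $\check f_i$, so that $w=1$.

If $x$ is generic, there is a unique $u\in\cN(R\ppart)$ such that
$\phi_\eta=y_\eta\cdot\pi_\eta\circ u$ for all $\eta$. The transform of
$\nabla$ by $u$ preserves $\cB^-$, so it has the form
$\partial_t+p_{-1}-b(t)$, and \eqref{horiz} becomes
$$y_\eta'/y_\eta=-\pr\eta{b(t)}-t^{-1}n_\eta.$$
The residue of the left side is a complex number. Hence
$n_\eta=\pr\eta{\mu-b_0}$, and $y_\eta$ equals $E_\eta$ times a generator of
$\CL^\eta$. In particular, the generic points are exactly the points of the
formal neighborhoods of the $Y_\mu$. Also, $x$ lies in $Y_\mu$ exactly when
$b\in\mu t^{-1}+\fh^*[[t]]$.

Conversely, take $b\in\Conn_\varpi(R)$, and let $u\in\cN(R\ppart)$ transform
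$\nabla$ into $\partial_t+p_{-1}-b(t)$. Put $n_\eta=\pr\eta{\mu-b_0}$ and
$\phi_\eta=E_\eta\cdot\pi_\eta\circ u$. Then \eqref{horiz} holds, so
$\varphi_\eta=\phi_\eta\circ\gamma^{-1}$ satisfies
$t\varphi_\eta'=\varphi_\eta\circ(\sN-n_\eta)$. Since $\sN-n_\eta$ is
nilpotent, $\varphi_\eta$ does not depend on $t$, and
$\varphi_\eta\circ\sN=n_\eta\varphi_\eta$. It is surjective and satisfies the
Pl\"ucker relations. It is an eigenvector of $\sigma$, because the exponents
of $\varphi_\eta\circ t^\xi$ are congruent modulo $\BZ$. This defines
$\iota(b)\in Y(R)$, and the two constructions are mutually inverse.
\end{proof}

By Krull's intersection theorem, applied on $Y'$, the map
$\iota^*:B_\eta\to\Fun(\Conn_\varpi)$ is injective. We regard $B_\eta$ as a
subspace of $\Fun(\Conn_\varpi)$.

\begin{prop}\label{sections}
Let $\eta\gg0$.

\noindent{\em(1)} We have $H^i(Y,\CL^\eta)=0$ for $i>0$, and
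$\ch B_\eta=\ch A\cdot\sum_{w\in W}q^{-\pr\eta{w\cdot\la}}$.

\noindent{\em(2)} As a module over $A[n_{\omega_1},\dots,n_{\omega_r}]$, the
space $B_\eta$ is generated by the products of coefficients of the series
$y_{\omega_i}(t)$, with $\eta_i$ factors for each $i$.
\end{prop}

\begin{proof}
The vanishing is Serre's theorem on $Y'$. For $n_0$ large we can write
$Y_\mu=Y'_\mu\times\mathbb A^\infty$. By Proposition~\ref{strata},
$\ch\Fun(Y_\mu)=\ch A$. Hence $\Fun(Y'_\mu)$ and $A'$ have the same Hilbert
series, and so $\dim Y'=\dim\Spec(A')$. It follows that the vector field
defining $Y$ is a regular section of the tangent bundle of $\Fl^\sigma$. Thus
$\CO_Y$ has a homogeneous Koszul resolution with terms
$A\otimes\Omega^p_{\Fl^\sigma}$.

The maximal torus of $\cG$ has $|W|$ fixed points on $\Fl^\sigma$, and the
fixed point formula gives
$$\sum_p(-1)^p\chi(\Fl^\sigma,\Omega^p\otimes\CL^\eta)=\sum_{w\in W}e^{w\eta}.$$
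Substituting $q^{\pr\kappa\xi+\pr\eta\rho}$ for $e^\kappa$, we obtain (1).

Let $Y_o$ be the fiber of $Y$ over the ideal $A_+$. The functions
$n_{\omega_i}$ and the coefficients of the $y_{\omega_i}(t)$ define a proper
map $Y_o\to\fh^*\times\prod_i\mathbb P^{m_i}$. This map is injective on
Artinian points: every such point is of the form $\iota(b)$, and $b$ is
recovered from the $n_{\omega_i}$ and the $y'_{\omega_i}/y_{\omega_i}$. So it
is a closed embedding. For $\eta\gg0$, Serre's theorem shows that the
products in (2) generate $\Gamma(Y_o,\CL^\eta)$ over
$\BC[n_{\omega_1},\dots,n_{\omega_r}]$, and also that
$\Gamma(Y_o,\CL^\eta)=B_\eta/A_+B_\eta$. The graded Nakayama lemma gives (2).
\end{proof}

\section{Statement of the main theorem}\label{state}

\ssec{The category}

All $\hg$-modules will be discrete and of the critical level. Let $\bO$ be
the category of those on which the Lie algebra $\fn+t\fg[[t]]$ of the
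unipotent radical of the Iwahori subgroup acts locally nilpotently, and on
which the center acts through $A$.

We use the following standard facts, see \cite{F1} and \cite{FG1}, Sect.~7.
The center is fixed by the loop group of the adjoint group. On vectors
killed by $t\fg[[t]]$ it acts through opers with a regular singularity, and
the functions of the residue act as the center $Z(\fg)$ of $U(\fg)$. The
Verma module $M_\mu$ has residue $W(-\mu-\rho)$.

It follows that every non-zero $M\in\bO$ receives a non-zero map from some
$M_\mu$, and that $\fh$ acts on $M$ locally finitely. By weights we always
mean generalized weights. The nilpotent part of the action of $\fh$ commutes
with $\hg$.

\ssec{The Wakimoto functor}

Let $T\in\QCoh(\Conn_\varpi)$, that is, let $T$ be a discrete module over
$\Fun(\Conn_\varpi)$. The Wakimoto module is $\BW(T)=M_\fg\otimes T$, where
$M_\fg$ is the Fock module of the $\beta\gamma$-system, with vacuum vector
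$\vac$. It has the following properties (\cite{F1}, Chapters 6 and 8).

\begin{itemize}
\item[(W1)] The subalgebra $\fn\ppart$ acts on the first factor only. As an
$\fn\ppart$-module, $M_\fg$ is induced from the $\fn[[t]]$-module of
functions on $\exp(\fn[[t]])$.
\item[(W2)] For $h\in\fh$, the current $h(z)$ is the sum of a current acting
on $M_\fg$ and of $\pr h{b(z)}$. The character of $M_\fg$ is
$\prod(1-e^{-\beta})^{-1}$, the product being over positive real affine roots.
\item[(W3)] The center acts on the second factor, through $\MT$. This fixes
our normalization of the Feigin-Frenkel isomorphism.
\end{itemize}

If $T$ is the algebra of functions on an infinitesimal neighborhood of
$Y_\mu$, the weights of $\BW(T)$ are bounded above. Hence $\BW$ takes values
in $\bO$. We write $\BW_\mu=\BW(\Fun(Y_\mu))$; this module has the same
character as $M_\mu$. For a $\BC$-point $b$ we write $\BW_b=\BW(\BC_b)$.

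\begin{thm}\label{main}
For every $\la\in\fh^*$ there exists an $A$-linear equivalence
$$\sF:D(\bO)\overset\sim\longrightarrow D(\QCoh(Y)),$$
which restricts to an equivalence of the bounded derived categories, and an
isomorphism
$$\sF(\BW(T))\simeq\iota_*(T),$$
functorial in $T\in\QCoh(\Conn_\varpi)$. Moreover, $\bO$ has a finitely
generated projective generator $P$, and $\CE=\sF(P)$ is a vector bundle.
\end{thm}

\ssec{Graded modules}\label{graded}

An energy grading on $M\in\bO$ is a $\BC$-grading in which $\fg\otimes t^{-n}$
has degree $n$. A vector of weight $\kappa$ and energy $c$ has affine weight
$\kappa-c\delta$. Let $\Ogr$ be the category of graded objects of $\bO$ whose
affine weight spaces are finite-dimensional, and whose affine weights lie
below finitely many given ones. Its morphisms are denoted by $\Hom_\gr$. Its
simple objects are the modules $L_\La$ with $\La\in W\cdot\la+\BC\delta$.
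Putting $q=e^{-\delta}$, we can write
$$\ch M=\sum_\mu c_\mu(q)\ch M_\mu,$$
where the $c_\mu$ belong to the integral domain $\sum_{c\in\BC}q^c\BC(\!(q)\!)$.

Let $\widehat W=W\ltimes\cLa$ be the extended affine Weyl group, where the
translation $t_\nu$ sends a root $\beta+n\delta$ to
$\beta+(n+\pr\beta\nu)\delta$. It acts on the affine weights of the critical
level by the dot action, and hence on characters, by
$w\cdot\ch M_\La=\ch M_{w\cdot\La}$. The subgroup $W$ permutes the
coefficients $c_\mu$, and $t_\nu$ multiplies $c_\mu$ by $q^{-\pr\nu{\mu+\rho}}$.

Let $\Psi(M)$ be the semi-infinite cohomology of $\fn^-\ppart$, with respect
to the lattice $t\fn^-[[t]]$, twisted by the character which is $1$ on the
$f_i\otimes t^0$ and vanishes on all other root vectors. It is graded by
energy. Call $\mu$ antidominant if $\pr{\check\al}{\mu+\rho}\notin\BZ_{>0}$
for all positive roots $\al$ of $\fg$. The next result is \cite{Ar2},
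Sects.~7.5--7.6, combined with the identification \cite{FF2} of the
W-algebra at the critical level with the center. See also \cite{FG1}, Sect.~18.

\begin{thm}[Arakawa]\label{arakawa}
On $\bO$, the cohomology $\Psi$ is concentrated in degree $0$, and so is an
exact functor. The $A$-module $\Psi(M_\mu)$ is freely generated by the class of
the highest weight vector. The space $\Psi(L_\mu)$ is one-dimensional if $\mu$
is antidominant, and is zero otherwise.
\end{thm}

In {\it loc.\ cit.} the modules are graded and $\fh$ acts semisimply. The
vanishing extends to $\Ogr$ by filtering with respect to the nilpotent part of
$\fh$. It extends to $M\in\bO$ because the graded module $M[q^{\pm1}]$ is a
union of objects of $\Ogr$. For $M\in\Ogr$ we obtain
\begin{equation}\label{chPsi}
\ch\Psi(M)=\ch A\cdot\sum_\mu c_\mu(q).
\end{equation}

\section{Twisting functors and projective modules}\label{twist}

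\ssec{Recollections}

Let $s$ be an affine simple reflection, with root $\al$ and
$\mathfrak{sl}_2$-triple $(e,\check\al,f)$. A module is $s$-integrable if $e$
and $f$ act on it locally nilpotently. For $w\in\widehat W$, let ${}^wM$ be
the twist of $M$ by a lift of $w$ to an automorphism of $\hg$. For any discrete
module $M$, the Ore localization $M[f^{-1}]$ is again a discrete module. We put
$$\BT_s(M)={}^s\bigl[M\to M[f^{-1}]\bigr]\quad\text{(in degrees $-1,0$)},
\qquad T_s(M)=H^0(\BT_s(M)).$$
Both cohomology functors of $\BT_s$ preserve $\bO$ and $\Ogr$. Note that $e$
acts surjectively on $T_sM$.

For $\tau$ of length zero, let $\BT_\tau=T_\tau$ be the twist by the diagram
automorphism, graded so that $T_\tau M_\La=M_{\tau\cdot\La}$. For a reduced
expression $w=s_1\cdots s_\ell\tau$, define $\BT_w$ and $T_w$ by composition.
Let $\fn_w$ be the sum of the root spaces $\hg_{-\beta}$ with $\beta>0$ and
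$w\beta<0$. Then $\BT_w(M)$ is the twist by $w$ of the complex obtained by
successively localizing at the root vectors of $\fn_w$. These are Arkhipov's
twisting functors, and we use the following properties (\cite{Ark}, \cite{AL},
and \cite{Ar1} for the affine case).

\begin{itemize}
\item[(T1)] Up to isomorphism, $T_w$ does not depend on the reduced expression.
\item[(T2)] If $M$ is free over $U(\fn_w)$, then $H^i(\BT_w(M))=0$ for $i\neq0$.
\item[(T3)] We have $T_sM_\La\simeq M_{s\cdot\La}$ unless
$\pr{\check\al}\La+1\in\BZ_{<0}$.
\end{itemize}

The right adjoint of $T_s$ is familiar in the finite-dimensional case
\cite{AS}. We need the following version.

\begin{lem}\label{adjoint}
There are functors $G_s,G^1_s$ on $\Ogr$, which turn short exact sequences into
six-term exact sequences, with the following properties.

\noindent{\em(1)} $G_s$ is right adjoint to $T_s$, and $M\simeq G_sT_sM$ if $f$ is
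injective on $M$.

\noindent{\em(2)} $G^1_sN$ is isomorphic to the largest $s$-integrable quotient of
$N$. It vanishes if $e$ is surjective on $N$.

\noindent{\em(3)} Both $\ch G_sN-\ch G^1_sN$ and $\sum(-1)^i\ch H^i(\BT_sN)$ are
equal to $s\cdot\ch N$.

\noindent{\em(4)} If $Q\in\Ogr$ is projective and $f$ is injective on it, then
$\Ext^1_\gr(T_sQ,N)$ embeds into $\Hom_\gr(Q,G^1_sN)$.
\end{lem}

\begin{proof}
Only finitely many simple subquotients of $N$ meet a given string of weights
$\kappa+\BZ\al$, because their highest weights lie in $W\cdot\la+\BC\delta$ and are
bounded above. Hence the part of $N$ on each string is a finitely generated
$\mathfrak{sl}_2$-module. On $N'={}^sN$, the operator $f$ is locally nilpotent, and
it is bijective between sufficiently high weights of each string. Put
$$Z(N)=\bigoplus_\kappa\varprojlim_k\,(N'_{\kappa+k\al},f).$$
This is the graded version of $\Hom_{U(\hg)}(U(\hg)[f^{-1}],N')$. So it is a
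$\hg$-module on which $f$ is invertible and the center acts through $A$. The functor
$Z$ is exact, by the Mittag-Leffler condition.

Let $G_sN$ and $G^1_sN$ be the kernel and the cokernel of $Z(N)\to N'$. They meet
only the strings that $N$ meets, and are bounded above on each of them, so they lie
in $\Ogr$. The cokernel is the twist of $N/\bigcap e^kN$, which gives (2). Maps
$M\to Z(N)$ correspond to maps $M[f^{-1}]\to N'$, which gives the adjunction. If $f$
is injective on $M$, then $Z(T_sM)=M[f^{-1}]$, since $M$ is bounded above on each
string. This proves (1).

The characters of $Z(N)$ and $N[f^{-1}]$ are killed by $1-e^{-\al}$. The affine Weyl
denominator is the product of $1-e^{-\al}$ and an $s$-invariant factor. Multiplying
by it, we obtain (3).

Finally, an extension $X$ of $T_sQ$ by $N$ has a connecting map
$Q=G_sT_sQ\to G^1_sN$. If this map vanishes, then $G_sX\to Q$ is surjective, and so
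has a section. By adjunction, the extension splits.
\end{proof}

Next we give an explicit wall-crossing functor. By a Verma flag we always mean a
finite one.

\begin{lem}\label{wall}
To every $M\in\Ogr$ on which $f$ is injective one can assign, exactly and
functorially, an extension
$$0\to M\to\Xi_sM\to T_sM\to0$$
in $\Ogr$, such that $e$ is surjective on $\Xi_sM$. If $M$ has a Verma flag, then so
does $\Xi_sM$.
\end{lem}

\begin{proof}
Let $\widetilde M$ be the space $M[x]$, on which $a\in\hg$ acts as
$\exp(x\ad f)(a)$. In particular, $e$ acts as $e-x\check\al-x^2f$, which is injective.
Put $\CM=\widetilde M[e^{-1}]/\widetilde M$. This is an object of $\bO$ on which $e$
is surjective. Since $\widetilde M/x\widetilde M=M$ and $M[e^{-1}]=0$, the snake
lemma gives an exact sequence
\begin{equation}\label{xseq}
0\to M\to\CM\overset{x}\to\CM\to0.
\end{equation}
Also, $\CM/(x-1)\CM=M'[e^{-1}]/M'$, where $M'$ is the twist of $M$ by $\exp(\ad f)$.
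This automorphism has the form $\exp(\ad e)\,\dot s\,\exp(\ad e)$, with $\dot s$ a lift
of $s$. Twisting by $\exp(\ad e)$ commutes with localization at $e$, and does not change
modules on which $e$ is locally nilpotent. Therefore $\CM/(x-1)\CM\simeq T_sM$.

Extend the grading of $M$ by affine weights to an ``external'' grading of
$\widetilde M$ and $\CM$, by giving $x$ the weight $\al$. It is compatible with the
action of $\hg$. On the other hand, $\check\al$ acts on $\CM$ locally finitely. For
$k\in\BC$, let $\CM_k$ be the part of $\CM$ on which the value of the external weight on
$\check\al$ exceeds the generalized eigenvalue of $\check\al$ by $2k$. This is a submodule,
and we grade it by the external weight minus $k\al$. We have $\CM=\bigoplus\CM_k$ and
$x\CM_k\subset\CM_{k+1}$. The submodule $M$ in \eqref{xseq} lies in $\CM_{-1}$.

Thus $x:\CM_k\to\CM_{k+1}$ is bijective for $k\neq-1$, and is surjective with kernel $M$
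for $k=-1$. Choose a set of representatives of $\BC/\BZ$ containing $-1$, and let $\Xi_sM$
be the sum of the corresponding $\CM_k$. It maps onto $\CM/(x-1)\CM$ with kernel $M$. Being
a direct summand of $\CM$, it has $e$ acting surjectively.

It remains to treat $M=M_\La$. If (T3) applies, we are done. Otherwise $M_\La$ embeds into
$M_{s\cdot\La}$ with an $s$-integrable quotient $L$. On $\widetilde L$ the operator $e$ is
locally nilpotent, so we have an exact sequence
$$0\to\widetilde L\to\CM(M_\La)\to\CM(M_{s\cdot\La})\to0.$$
The operator $\exp(xf)$ identifies $\widetilde L$ with the untwisted module $L[x]$, so
$\widetilde L$ has components only for $k\in\BZ_{\geq0}$. Hence
$\Xi_sM_\La\simeq\Xi_sM_{s\cdot\La}$, and (T3) applies to $s\cdot\La$.
\end{proof}

\begin{lem}\label{criterion}
Suppose that $Q\in\Ogr$ has a Verma flag and that $\Ext^1_\gr(Q,L)=0$ for all simple $L$.
Then $Q$ is projective in $\Ogr$ and in $\bO$.
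\end{lem}

\begin{proof}
Let $M_{\La_j}$ be the factors of the flag. Any $N\in\Ogr$ has a finite filtration in which
each subquotient is simple or has no weight $\geq\La_j$ for any $j$. In both cases
$\Ext^1_\gr$ from $Q$ vanishes. So $Q$ is projective in $\Ogr$.

Given a surjection $p:M\to Q$ in $\bO$, consider the graded module $\bigoplus_cp^{-1}(Q_c)$,
where $Q_c$ is the component of energy $c$. Some finitely generated graded submodule of it
surjects onto $Q$, and this submodule lies in $\Ogr$. A section of this surjection gives a
section of $p$.
\end{proof}

\ssec{The module $\Pi$}

In the category $\CO$ of $\fg$ deformed over $\BC[[\fh]]$, take the sum of the projective
covers of the simple modules with antidominant highest weight in $W\cdot\la$, see \cite{Soe}.
By BGG reciprocity, it has a flag in which the deformed Verma module of each weight
$\mu\in W\cdot\la$ occurs once. Such a Verma module is flat over $Z(\fg)$. Its fiber is
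filtered by copies of the ordinary Verma module, and their number is the order of the
stabilizer of $\mu$.

Let $\Pi_\fin$ be the fiber of this sum over $Z(\fg)$. It is projective among the locally
$\fn$-nilpotent $\fg$-modules on which $Z(\fg)$ acts by the character attached to $\la$. Let
$\Pi\in\Ogr$ be the module induced from the $\fg[[t]]$-module $\Pi_\fin$, placed in energy $0$.
It has a Verma flag with factors $M_{w\cdot\la}$, one for each $w\in W$. Its simple graded
quotients are the $L_\mu$ with $\mu$ antidominant, each occurring once. For $\la=0$ this module
was studied in \cite{FG1}.

\begin{prop}\label{Pi}
The module $\Pi$ is projective, and $\Hom(\Pi,-)\simeq\Psi$ on $\Ogr$.
\end{prop}

\begin{proof}
Let $\vee$ denote contragredient duality. The Chevalley anti-involution preserves the center and
reverses its grading. Hence $J=(M_\La/A_+M_\La)^\vee$ is the submodule of $M_\La^\vee$ killed by the
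central elements that lower the energy. It lies in $\Ogr$ and contains $L=L_\La$.

\step1 We claim that any extension $X\in\Ogr$ of $\Pi$ by $J$ splits. Let $X_0$ be the component of
$X/t^{-1}\fg[t^{-1}]X$ in the energy of $\La$, and let $J_0$ be the component of $J$ in that energy.
Since $\Pi$ is free over $t^{-1}\fg[t^{-1}]$, the $\fg$-module $X_0$ is an extension of $\Pi_\fin$ or
of $0$ by $J_0$. It is dual to a space of $t\fg[[t]]$-invariants in $X^\vee$, so $Z(\fg)$ acts on it by
scalars. Hence there is a retraction $X_0\to J_0$.

As $M_\La^\vee$ is coinduced from $J_0$, we obtain a map $X\to M_\La^\vee$ extending the embedding of $J$.
Its image lies in $J$, because $X\in\bO$. This proves the claim.

\step2 By Theorem~\ref{arakawa}, $\dim\Hom(\Pi,N)=\dim\Psi(N)$ for simple $N\in\Ogr$. So
$\dim\Hom(\Pi,N)\leq\dim\Psi(N)$ for all $N\in\Ogr$. Moreover,
$$\dim\Psi(J)=\dim\Psi(M_\La/A_+M_\La)=1,$$
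while $\Hom(\Pi,J)=\Hom_\fg(\Pi_\fin,J_0)\neq0$. Thus the image of $\Hom(\Pi,J)$ in $\Hom(\Pi,J/L)$ has
dimension $1-\dim\Psi(L)=\dim\Psi(J/L)$, and so it is everything. Together with Step~1, this gives
$\Ext^1_\gr(\Pi,L)=0$. By Lemma~\ref{criterion}, $\Pi$ is projective.

Choose an element of $\Psi(\Pi)$ of energy $0$ with non-zero image in $\Psi(L_\mu)$ for each antidominant
$\mu$. It defines a map of exact functors $\Hom(\Pi,-)\to\Psi$. This map is bijective on simple objects,
and hence on $\Ogr$.
\end{proof}

Let $\CP$ be the smallest class of graded modules that contains $\Pi$ and is closed under shifts of the
grading, finite sums, direct summands, and the functors $T_\tau$ and $\Xi_s$.

\begin{prop}\label{generator}
The modules in $\CP$ are projective and have Verma flags. Every $L_\La$ has a projective cover in $\CP$.
The sum $P$ of the covers of the $L_\mu$ is a projective generator of $\bO$.
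\end{prop}

\begin{proof}
Suppose that $Q$ is projective and has a Verma flag. For $L$ simple we have an exact sequence
$$\Hom_\gr(\Xi_sQ,L)\to\Hom_\gr(Q,L)\to\Ext^1_\gr(T_sQ,L)\to\Ext^1_\gr(\Xi_sQ,L)\to0.$$
If $L$ is not $s$-integrable, the third term vanishes by Lemma~\ref{adjoint}(4). If $L$ is $s$-integrable,
the first term vanishes, as $e$ is surjective on $\Xi_sQ$. In that case the dimension of the third term is
at most that of the second, by the same lemma. In both cases the last term vanishes. So $\Xi_sQ$ is
projective, by Lemmas~\ref{wall} and~\ref{criterion}.

Let $\CS$ be the class of $N\in\Ogr$ with $\Hom_\gr(Q,N)=0$ for all $Q\in\CP$. It is stable under quotients,
and hence under $G^1_s$. It is stable under $T_\tau$. It is stable under $G_s$, because $T_sQ$ is a quotient
of $\Xi_sQ$. By Lemma~\ref{adjoint}(3), the span of the characters of modules in $\CS$ is stable under
$\widehat W$. Since $\Psi$ vanishes on $\CS$, formula \eqref{chPsi} shows that, for $N\in\CS$,
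$$\sum_\mu c_\mu(q)\,q^{-\pr\nu{\mu+\rho}}=0\qquad\text{for all }\nu\in\cLa.$$
Distinct characters of $\cLa$ are linearly independent. So all the $c_\mu$ vanish, and $\CS=0$.

Therefore each $L_\La$ is a quotient of an indecomposable module in $\CP$, which is its projective cover.
This cover also surjects onto $M_\La$. It follows that $\Hom(P,M)\neq0$ for every non-zero $M\in\bO$.
\end{proof}

Thus $\bO$ is the category of right $\End(P)$-modules, and Proposition~\ref{Pi} holds on all of $\bO$. Let
$\CK\subset D(\bO)$ be the thick subcategory generated by $P$, that is, the subcategory of compact objects.

\begin{prop}\label{braid}
The derived functors $LT_s$ are autoequivalences of $D(\bO)$, of $\CK$, and of the bounded homotopy category
of $\CP$. If $s\in W$, then $T_s\Pi\simeq\Pi$.
\end{prop}

\begin{proof}
For $Q\in\CP$, the module $LT_sQ=T_sQ$ has the projective resolution $Q\to\Xi_sQ$. By Lemma~\ref{adjoint},
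for $Q,Q'\in\CP$ we have $\Hom(T_sQ,T_sQ')=\Hom(Q,Q')$ and $\Ext^1(T_sQ,T_sQ')=0$. So $LT_s$ is fully faithful
on each of the three categories.

Let $\CP^s$ be the set of classes of indecomposable $Q\in\CP$ with $G^1_sQ=0$. It is finite up to shifts of
the grading. For $Q\in\CP^s$ we have $\Ext^1_\gr(T_sQ,Q)=0$. So $T_sQ$ is a summand of $\Xi_sQ$, and it lies in
$\CP^s$. The resulting map $\CP^s\to\CP^s$ is injective and commutes with shifts, so it is bijective. For any
$Q\in\CP$, the module $\Xi_sQ$ is a sum of elements of $\CP^s$. Thus $\Xi_sQ$ and $T_sQ$ lie in the image of $LT_s$,
and hence so does $Q$.

Let $s\in W$. Simple modules with antidominant highest weight are not $s$-integrable, so $T_s\Pi$ is projective.
For $L$ simple, $\Hom(T_s\Pi,L)=\Psi(G_sL)$ and $\Psi(G^1_sL)=0$. By Lemma~\ref{adjoint}(3) and \eqref{chPsi},
$\Psi(G_sL)$ has the same character as $\Psi(L)=\Hom(\Pi,L)$. Hence $T_s\Pi\simeq\Pi$.
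\end{proof}

\ssec{The objects $P_\nu$}

By (T1) and (T2), $LT_{ww'}\simeq LT_w\circ LT_{w'}$ whenever the lengths add. So the extended affine braid group
acts on $D(\bO)$, up to isomorphisms of functors. For $\nu$ dominant put $\theta_\nu=LT_{t_\nu}$, and extend this
multiplicatively to all $\nu\in\cLa$. By \cite{Lu}, Sect.~2, the braid group is generated by the $\theta_\nu$ and the
$LT_s$ with $s\in W$, and we have
$$LT_s\,\theta_\nu\simeq\theta_\nu\,LT_s\ \text{ if }\pr\al\nu=0,\qquad
\theta_\nu\simeq LT_s\,\theta_{s\nu}\,LT_s\ \text{ if }\pr\al\nu=1.$$
Define $P_\nu=\theta_\nu^{-1}(\Pi)$. It is a bounded complex of modules from $\CP$. Since $T_s\Pi\simeq\Pi$,
\begin{equation}\label{bernstein}
LT_s(P_\nu)\simeq P_{s\nu}\qquad\text{if } s\in W\text{ and }\pr\al\nu\in\{0,1\}.
\end{equation}
For $\eta$ dominant, $\theta_\eta\Pi$ is a module, by (T2). Using Lemma~\ref{adjoint}(3) and \eqref{chPsi}, we obtain
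\begin{equation}\label{homs}
\begin{gathered}
\Hom(P_{\nu+\eta},P_\nu[i])=0\quad\text{for }i\neq0,\\
\ch\Hom(P_{\nu+\eta},P_\nu)=\ch\Psi(\theta_\eta\Pi)=\ch A\cdot\sum_{w\in W}q^{-\pr\eta{w\cdot\la+\rho}}.
\end{gathered}
\end{equation}

\section{Drinfeld-Sokolov functors and vertex operators}\label{DS}

In this section $\nu$ is strictly dominant and $\eta$ is dominant.

\ssec{}

Let $C(M)=M\otimes\bigwedge^{\infty/2}$ be the standard semi-infinite complex of $\fn\ppart$ with respect to the lattice
$\fn[[t]]$, with differential $d$. Let $\psi^*_{i,n}$ be the fermion dual to $e_i\otimes t^{-n}$. We denote by $C_\nu(M)$
the same space with the differential
$$d+\chi_\nu,\qquad\chi_\nu=\sum_i(-1)^{\nu_i}\psi^*_{i,\nu_i},$$
and by $\Psi^j_\nu(M)$ its cohomology. These functors extend to $D^b(\bO)$. If $M$ is graded, we grade $C_\nu(M)$ by
$$\text{energy}-\pr\nu{\text{weight}}.$$

By (W1), $C_\nu(\BW(T))=C_\nu(M_\fg)\otimes T$. By the semi-infinite Shapiro lemma, the cohomology of $C_\nu(M_\fg)$ is that
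of $\fn[[t]]$ with coefficients in the functions on $\exp(\fn[[t]])$. It is therefore spanned by the vacuum vector; compare
\cite{FG1}, Sect.~12.4. Thus
\begin{equation}\label{PsiW}
\Psi^0_\nu(\BW(T))=T,\qquad\Psi^j_\nu(\BW(T))=0\ \text{ for }j\neq0.
\end{equation}

\begin{prop}\label{represent}
For $X\in D^b(\bO)$ there are functorial $A$-linear isomorphisms
$$\Hom(P_\nu,X[j])\simeq\Psi^j_\nu(X),$$
which raise the grading by $\pr\nu\rho$. On $\bO$, the functors $\Psi^j_\nu$ vanish for $j>0$. On modules which are free over
$t^{-1}\fn[t^{-1}]$ they vanish for $j\neq0$. For $M\in\Ogr$,
\begin{equation}\label{euler}
\sum_j(-1)^j\ch\Psi^j_\nu(M)=\ch A\cdot\sum_\mu c_\mu(q)\,q^{-\pr\nu\mu}.
\end{equation}
\end{prop}

\begin{proof}
Put $w=w_0t_\nu$, where $w_0\in W$ is the longest element. The algebra $\fn_w$ is spanned by the $e_\beta\otimes t^{-n}$, where
$\beta$ is a positive root of $\fg$ and $1\leq n<\pr\beta\nu$. Hence $\ell(t_\nu)=\ell(w_0)+\ell(w)$. Since $T_{w_0}\Pi\simeq\Pi$,
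$$\Hom(P_\nu,X[j])=\Hom(\Pi,LT_wX[j])=\Psi\bigl(H^j(\BT_wX)\bigr).$$
The last equality holds because $\BT_w$ is a bounded complex of exact functors which resolves $T_w$ on projective modules. By
Theorem~\ref{arakawa}, the last group is the $j$-th cohomology of the complex that computes $\Psi$, applied to $\BT_wX$.

Now $w^{-1}$ takes $\fn^-\ppart$ to $\fn\ppart$, and it takes the lattice $t\fn^-[[t]]$ to $\fn[[t]]\oplus\fn_w$. It takes the
character defining $\Psi$ to one which is conjugate to $\chi_\nu$ under $\exp(\fh)$. The change of lattice shifts the cohomological
degree by $\dim\fn_w=\ell(w)$. So the leftmost term ${}^wX[\ell(w)]$ of $\BT_wX$ contributes exactly $C_\nu(X)$.

Every other term is the twist of a module $M$ on which some root vector $a\in\fn_w$ is invertible. We claim that $C_\nu(M)$ is
acyclic. The character $\chi_\nu$ vanishes on $a$. So, by Cartan's formula, the diagonal action of $a$ on $C_\nu(M)$ is homotopic to
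zero. On the other hand, this action is invertible, because $a$ is locally nilpotent on $\bigwedge^{\infty/2}$. This proves the claim,
and gives the isomorphism. The vanishing statements follow from it and from (T2).

All these constructions are homogeneous, so the isomorphism shifts the grading by a constant. By Lemma~\ref{adjoint}(3) and
\eqref{chPsi}, the Euler characteristic of $\Hom(P_\nu,M[\bullet])$ is $\ch A\cdot\sum c_\mu(q)q^{-\pr\nu{\mu+\rho}}$. For $M=\BW_\mu$,
formula \eqref{PsiW} gives $\ch\Psi^0_\nu(M)=q^{-\pr\nu\mu}\ch A$. So the constant is $\pr\nu\rho$, and \eqref{euler} follows.
\end{proof}

\ssec{Vertex operators}

For $h\in\fh$, let $\hat h_m$ be the diagonal action of $h\otimes t^m$ on $C(M)$. These operators commute with $d$. They also commute
with each other, since the level of the fermions cancels the critical level. We have
$$[\hat h_m,\psi^*_{i,n}]=-\pr{\al_i}h\,\psi^*_{i,n+m}.$$
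Regard $\eta$ as an element of $\fh$. For $M\in\bO$, define an operator on $C(M)$ by the following formula on vectors of weight $\kappa$:
$$\Upsilon_\eta(z)=\exp\Bigl(-\sum_{m>0}\hat\eta_{-m}\frac{z^m}m\Bigr)\exp\Bigl(\sum_{m>0}\hat\eta_m\frac{z^{-m}}m\Bigr)z^{-\pr\eta\kappa}
=\sum_{c\in\BC}\Upsilon_{\eta,c}\,z^c.$$
The second exponential is a finite sum on every vector. So the $\Upsilon_{\eta,c}$ are well defined. They commute with each other and
are functorial in $M$.

\begin{prop}\label{vertex}
The operator $\Upsilon_{\eta,c}$ is a map of complexes $C_\nu(M)\to C_{\nu+\eta}(M)$ of degree $c$. For $M=\BW(T)$, the induced
endomorphism of $T$ is the multiplication by $y_{\eta,c}$.
\end{prop}

\begin{proof}
Write $u^n$ for $\psi^*_{i,n}$, so that the $i$-th summand of $\chi_\nu$ is $(-u)^{\nu_i}$. Conjugation by the last two factors of
$\Upsilon_\eta(z)$ multiplies it by the polynomial
$$(1-u/z)^{\eta_i}z^{\eta_i}=(-u)^{\eta_i}(1-z/u)^{\eta_i}.$$
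Conjugation by the first factor multiplies it by the power series $(1-z/u)^{-\eta_i}$. Hence
$\Upsilon_\eta(z)\chi_\nu=\chi_{\nu+\eta}\Upsilon_\eta(z)$. On vectors of weight $\kappa$, the operator $\Upsilon_{\eta,c}$ preserves the
weight and raises the energy by $c+\pr\eta\kappa$. So it has degree $c$.

By (W2), on $C(M_\fg)\otimes T$ the operator $\Upsilon_\eta(z)$ is the tensor product of an operator $\Upsilon^0_\eta(z)$ on $C(M_\fg)$ and
of the series $E_\eta(z)$ of \eqref{E}. The first factor intertwines $C_\nu(M_\fg)$ and $C_{\nu+\eta}(M_\fg)$, by the same calculation. We
have $\Upsilon^0_\eta(z)\vac=\vac+\sum_{c>0}v_cz^c$, where $v_c$ is a cocycle of degree $c$. The cohomology of $C_{\nu+\eta}(M_\fg)$ lies in
degree $0$, so each $v_c$ is a coboundary. Thus $\Upsilon_\eta(z)$ acts on $T$ by $E_\eta(z)$, which equals $y_\eta(z)$ by
Proposition~\ref{strata}.
\end{proof}

By Proposition~\ref{represent} and the Yoneda lemma, $\Hom(P_{\nu+\eta},P_\nu)$ is the space of natural transformations
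$\Psi^0_\nu\to\Psi^0_{\nu+\eta}$ of functors on $D^b(\bO)$. Evaluating such a transformation on the modules $\BW(T)$, we obtain an endomorphism of
the forgetful functor on $\QCoh(\Conn_\varpi)$, that is, a function. This defines a map
$$\on{ev}:\Hom(P_{\nu+\eta},P_\nu)\to\Fun(\Conn_\varpi),$$
which takes compositions to products.

\begin{thm}\label{ring}
For $\eta\gg0$, the map $\on{ev}$ is an isomorphism of $\Hom(P_{\nu+\eta},P_\nu)$ onto $B_\eta$.
\end{thm}

\begin{proof}
Grade $H=\Hom(P_{\nu+\eta},P_\nu)$ by the degree of natural transformations. By Proposition~\ref{represent}, this is the grading in \eqref{homs}
shifted by $\pr\eta\rho$. Comparing with Proposition~\ref{sections}(1), we find that $\ch H=\ch B_\eta$. The graded components are
finite-dimensional.

Let $H'\subset H$ be spanned by the compositions of elements of $A$, of nilpotent parts of elements of $\fh$, and of the operators
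$\Upsilon_{\omega_i,c}$. The map $\on{ev}$ is the identity on $A$, by (W3). It sends the nilpotent part of $\omega_i$ to $-n_{\omega_i}$, by (W2), and
it sends $\Upsilon_{\omega_i,c}$ to $y_{\omega_i,c}$. By Proposition~\ref{sections}(2), it is a surjection $H'\to B_\eta$ that preserves degrees. Hence
$H'=H$, and this surjection is bijective.
\end{proof}

\section{Proof of the main theorem}\label{proof}

For $\nu$ strictly dominant, let $\CK_\nu\subset\CK$ be the thick subcategory generated by the $P_{\nu+\eta}$ with $\eta$ dominant. We begin by showing
that it does not depend on $\nu$.

\begin{lem}\label{detect}
Let $X$ be a bounded complex of modules from $\CP$, with differentials of degree $0$. Suppose that $\Hom(X,\BW_b[j])=0$ for all $j$ and all
$b=\mu t^{-1}$. Then $X=0$ in $D(\bO)$.
\end{lem}

\begin{proof}
We may assume that $X$ is minimal, so that the complexes $\Hom_\gr(X,L_\La)$ have zero differentials. Suppose that $X\neq0$, and let
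$\La=\mu-c\delta$ be minimal among the weights for which this complex is non-zero. Grade $\BW_{\mu t^{-1}}$ so that its highest weight is $\La$.
It contains $L_\La$ once as a subquotient, and its other simple subquotients have smaller highest weights. As the terms of $X$ are projective, the
complex $\Hom_\gr(X,\BW_{\mu t^{-1}})$ is isomorphic to $\Hom_\gr(X,L_\La)$. This is a contradiction.
\end{proof}

\begin{prop}\label{koszul}
The subcategory $\CK'=\CK_\nu$ does not depend on $\nu$. It is stable under all the $\theta_\eta$, $\eta\in\cLa$, and contains all the $P_\eta$.
\end{prop}

\begin{proof}
Fix a fundamental coweight $\omega$. The operators $\Upsilon_{\omega,-\pr\omega\mu}$, $\mu\in W\cdot\la$, commute with each other. Let $m$ be their number.
They define a Koszul complex
$$P_{\nu+m\omega}\to\dots\to P_{\nu+\omega}^{\oplus m}\to P_\nu$$
in the bounded homotopy category of $\CP$, once the gradings are suitably shifted. By \eqref{homs} there are no negative Ext groups from a term to a later
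one. So this complex has a convolution $X$, that is, an iterated cone.

By \eqref{PsiW} and Proposition~\ref{vertex}, the groups $\Hom(X,\BW_b[\bullet])$ are computed by the Koszul complex of the values of the sections
$y_{\omega,-\pr\omega\mu}$ at $b$. For $b=\mu t^{-1}$ we have $y_\omega(t)=t^{-\pr\omega\mu}$, so one of these values is $1$, and the Koszul complex is exact.
By Lemma~\ref{detect}, $X=0$. Hence $P_\nu\in\CK_{\nu+\omega}$.

Applying this to every $\nu+\eta$, we obtain $\CK_\nu=\CK_{\nu+\omega}$. For $\eta$ dominant we have $\theta_\eta^{-1}(\CK_\nu)=\CK_{\nu+\eta}$, and the remaining
assertions follow.
\end{proof}

\ssec{The functor}

Fix $\eta_0\gg0$. Then $Y$ is the Proj of the algebra $B=A\oplus\bigoplus_{k\geq1}B_{k\eta_0}$. By Theorem~\ref{ring}, for $X\in D(\bO)$ the space
$\bigoplus_{k\geq1}\Hom(P_{k\eta_0},X)$ is a graded $B$-module. Let $\sF^0(X)$ be the associated quasi-coherent sheaf on $Y$.

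By Proposition~\ref{represent}, the restriction of $\sF^0$ to $\bO$ is right exact, and $\sF^0(Q[j])=0$ for $Q$ projective and $j\neq0$. Define
$\sF:D(\bO)\to D(\QCoh(Y))$ as the left derived functor of this restriction. It is $A$-linear and commutes with direct sums. By the vanishing just noted,
\begin{equation}\label{HF}
H^j(\sF(X))=\sF^0(X[j]).
\end{equation}

\ssec{Proof of Theorem~\ref{main}}\hfill

\step1 Take $X=\BW(T)$. By \eqref{PsiW} and \eqref{HF}, $\sF(X)$ is the sheaf associated with $\bigoplus_{k\geq1}T$. By the definition of $\on{ev}$, the algebra $B$
acts on this space through $\iota^*$. So this $B$-module is $\bigoplus_{k\geq1}\Gamma(Y,\iota_*T\otimes\CL^{k\eta_0})$, and
$$\sF(\BW(T))\simeq\iota_*T,$$
functorially in $T$.

\step2 Let $\nu$ be strictly dominant. For $k$ large, $\Hom(P_{k\eta_0},P_\nu[j])$ is $B_{k\eta_0-\nu}$ if $j=0$, and vanishes otherwise. Hence $\sF(P_\nu)\simeq\CL^{-\nu}$.
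For $\eta\gg0$, the map
$$\sF:\Hom(P_{\nu+\eta},P_\nu[j])\to\Ext^j(\CL^{-\nu-\eta},\CL^{-\nu})$$
is bijective. Indeed, for $j=0$ it is the map $\on{ev}$, and for $j\neq0$ both sides vanish.

By Proposition~\ref{koszul}, the $P_{\nu+\eta}$ with $\eta\gg0$ generate $\CK'$. So $\sF$ is bijective on $\Hom(X,P_\nu[j])$ for all $X\in\CK'$. Letting $\nu$ vary, we see
that $\sF$ is fully faithful on $\CK'$. The image of $\CK'$ is the thick subcategory generated by the $\CL^{-\nu}$. Since $\CL^{\crho}$ is ample, this is the category of all
perfect complexes on $Y$.

\step3 We claim that $\CK'=\CK$. Let $s\in W$ be a simple reflection with root $\al$. We first observe that the $\CL^{-\nu}$, with $\nu$ strictly dominant and
$\pr\al\nu\in\{1,2\}$, generate the perfect complexes on $Y$. As $Y$ is affine over $\Fl$, it suffices to check this on $\Fl$. There it holds because $\Fl$ is a
$\mathbb P^1$-bundle over the partial flag variety attached to $s$, and these line bundles include two consecutive twists along the fibers, tensored with all powers of an ample
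line bundle from the base.

By Step~2, the corresponding $P_\nu$ generate $\CK'$. Applying a suitable $\theta_\eta$, we find that $\CK'$ is generated by the $P_\nu$ with $\pr\al\nu\in\{0,1\}$. It is likewise
generated by the $P_\nu$ with $\pr\al\nu\in\{-1,0\}$. By \eqref{bernstein}, $LT_s(\CK')=\CK'$.

Therefore $\CK'$ is stable under the whole extended affine braid group. It contains $\Pi=P_0$. If it contains $Q\in\CP$, then it contains $T_\tau Q$, and it contains the extension
$\Xi_sQ$ of $T_sQ$ by $Q$ for every affine simple reflection $s$. So it contains $\CP$, and the claim follows.

\step4 The functor $\sF$ commutes with direct sums, and it is an equivalence between the compact objects of two compactly generated categories. Hence it is an equivalence.

A complex $X\in D(\bO)$ is bounded if and only if $R\Hom(P,X)$ is bounded, that is, if and only if $R\Hom(X',X)$ is bounded for every compact $X'$. The last criterion also holds on
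$Y$, by Beilinson's resolution of the diagonal on an ambient projective space. So $\sF$ identifies the bounded derived categories.

Finally, $\CE=\sF(P)$ is a perfect complex, and so comes from $Y'$ for $n_0$ large. Every $\BC$-point of $Y$ has the form $\iota(b)$. The complex
$R\Hom(\CE,\BC_{\iota(b)})=\Hom(P,\BW_b)$ is concentrated in degree $0$. Hence $\CE$ is a vector bundle. \qed

\section{Applications}\label{appl}

\ssec{Irreducibility}

Any $b\in t^{-1}\fh^*[[t]]$ is a point of $\Conn_\varpi$ for $\la=b_0$. Recall that an element of $\cG$ is regular if its centralizer has dimension $r$. Equivalently, it lies in
only finitely many Borel subgroups.

\begin{thm}\label{irred}
Let $b\in t^{-1}\fh^*[[t]]$. The module $\BW_b$ is irreducible if and only if the monodromy of the oper $\chi=\MT(b)$ is a regular element of $\cG$.
\end{thm}

\begin{proof}
Suppose that the monodromy is regular, so that $Y_\chi$ is finite. Let $N\subset\BW_b$ be a submodule. By \eqref{HF}, the cohomology sheaves of $\sF(N)$ and $\sF(\BW_b/N)$ are supported
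on $Y_\chi$. On such sheaves the functor $\Hom(\CE,-)$ is exact and faithful, and has no higher derived functors. Since $R\Hom(\CE,\sF(N))=\Hom(P,N)$ lies in degree $0$, the complex
$\sF(N)$ is a sheaf. The same holds for $\sF(\BW_b/N)$. These two sheaves form a short exact sequence whose middle term is the skyscraper $\BC_{\iota(b)}$. So one of them vanishes.

Suppose that the monodromy is not regular. Each connected component of $Y_\chi$ is a Springer fiber of a non-regular nilpotent element for the centralizer of $\sigma$, and so has positive
dimension. Choose $b'\neq b$ such that $\iota(b')$ lies in the same component as $\iota(b)$.

The algebra $\End(P)$ acts on the vector bundle $\CE^*$, whose fibers at these two points are $\Hom(P,\BW_b)$ and $\Hom(P,\BW_{b'})$. The trace of any element of $\End(P)$ is a regular
function, so it is constant on a connected projective variety. Thus the two fibers have the same composition factors. If $\BW_b$ were irreducible, we would have $\BW_b\simeq\BW_{b'}$. This is
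impossible, since $\sF$ sends these modules to different skyscrapers.
\end{proof}

\ssec{Weyl modules}

Let now $\la$ be dominant integral, and let $\BV^\la\in\Ogr$ be the Weyl module induced from the finite-dimensional $\fg$-module of highest weight $\la$. In this case $\Fl^\sigma=\Fl$ and
$\sN\in A\otimes\cn$. Put
$$Z=\{\sN=0\}\times\Fl\subset Y,\qquad Z_w=\{\sN=0\}\times\Fl_w,$$
where $\Fl_w=\cN w^{-1}\cB^-/\cB^-$ is the Schubert cell of codimension $\ell(w)$. The scheme $\{\sN=0\}$ classifies the opers in $\Spec(A)$ that have no monodromy.

Over $\Fl_w$, the lowest exponent that can occur in $y_\eta(t)$ is $-\pr\eta{w\cdot\la}$. The corresponding coefficient is a non-zero multiple of the component of weight $w^{-1}\eta$ in $g_0v_\eta$.
This component is non-zero: a Borel subalgebra containing an element of $p_{-1}+\cb$ is opposite to $\cb$, as in the proof of Proposition~\ref{strata}. Hence $Z_w$ is the reduced intersection of $Z$
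with $Y_{w\cdot\la}$, as a set.

Since $\cN$ acts freely on $\Fl_1$, we have $Z_1=Y_\la$ as schemes. This is an affine space with $\ch\Fun(Y_\la)=\ch A$. It follows that $Z$ is integral, and that
\begin{equation}\label{chreg}
\ch\Fun(\{\sN=0\})=\ch A\cdot\prod_{\al>0}\bigl(1-q^{\pr{\check\al}{\la+\rho}}\bigr).
\end{equation}

\begin{prop}\label{weyl}
We have $\sF(\BV^\la)\simeq\CL^{-\crho}|_Z$.
\end{prop}

\begin{proof}
The module $\BV^\la$ is free over $t^{-1}\fn[t^{-1}]$. By Proposition~\ref{represent}, $\Psi^j_{\crho+\eta}(\BV^\la)=0$ for $j\neq0$, and
$$\ch\Psi^0_{\crho+\eta}(\BV^\la)=\ch A\cdot\sum_{w\in W}(-1)^{\ell(w)}q^{-\pr{\crho+\eta}{w\cdot\la}}=q^{-\pr\crho\la}\ch\Gamma(Z,\CL^\eta).$$
The second equality follows from \eqref{chreg} and the Weyl character formula for $V^\eta$.

The energy zero part of $\BW_\la$ is a contragredient Verma module over $\fg$. So there is a map $\BV^\la\to\BW_\la$ taking the highest weight vector $v$ to $\vac\otimes1$. The vector $v$ defines a class in
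$\Psi^0_\crho(\BV^\la)$, of degree $-\pr\crho\la$, which maps to $1\in\Fun(Y_\la)$.

For $\eta\gg0$, the subspace $B_\eta\cdot v\subset\Psi^0_{\crho+\eta}(\BV^\la)$ therefore maps onto the image of $B_\eta$ in $\Fun(Y_\la)$. This image is $\Gamma(Z,\CL^\eta)$, by Serre's theorem and the integrality of
$Z$. Comparing characters, we obtain isomorphisms $\Psi^0_{\crho+\eta}(\BV^\la)\simeq\Gamma(Z,\CL^\eta)$, compatible with the action of $B$. It remains to use \eqref{HF}.
\end{proof}

Consider the Cousin resolution of $\CL^{-\crho}|_Z$ with respect to the $Z_w$. Its terms are direct images under $\iota$. Applying $\sF^{-1}$, we obtain the following.

\begin{cor}\label{BGG}
For every dominant integral $\la$ there is an exact sequence $0\to\BV^\la\to C^0\to C^1\to\cdots$, in which
$$C^k=\bigoplus_{\ell(w)=k}\BW\bigl(H^k_{Z_w}(Z,\CL^{-\crho})\bigr).$$
\end{cor}

\ssec{Regular opers}

Finally, let $\la=0$. Then $Z$ is the scheme of regular Miura opers, on which the functor $\sG$ of \cite{FG2} is defined. On $Z$, the map $\iota$ is the identification of parameters used there: it extends a
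horizontal reduction from the punctured disc to the disc. We need three facts from \cite{FG2}, Sects.~3--4.

\begin{itemize}
\item[(a)] On direct images from affine open subsets, $\sG$ is an exact functor to $\bO$ that commutes with direct sums. In general it is computed by a \v Cech complex, and so can be viewed as a functor
$D^b(\QCoh(Z))\to D^b(\bO)$.
\item[(b)] We have $\sG(\CO_Z)\simeq\BV^0$.
\item[(c)] For $\CT$ supported on the formal neighborhood of $Z_w$, there is a functorial isomorphism $\sG(\CT\otimes\CL^{\crho-w(\crho)})\simeq\BW(\CT)$. This is the main theorem of {\it loc.\ cit.}
\end{itemize}

\begin{prop}\label{compare}
For $\CT\in D^b(\QCoh(Z))$ there is a functorial isomorphism $\sG(\CT)\simeq\sF^{-1}(\CT\otimes\CL^{-\crho})$.
\end{prop}

\begin{proof}
Put $\Phi=\sF\circ\sG$. By (c) and Theorem~\ref{main}, on sheaves supported on the formal neighborhood of $Z_w$, the functor $\Phi$ is the tensor product with a line bundle. Every bounded complex has a finite
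filtration by its local cohomology along the $Z_w$.

Let $j:U\hookrightarrow Z$ be the preimage of an affine open subset of $\Fl$. Using the filtration, we see that $\Phi(j_*\CO_U)$ is a direct image from the part of $Y$ lying over this open subset. We also see that
$\Phi(\CO_Z)\to\Phi(j_*\CO_U)$ is an isomorphism over that part. By (b) and Proposition~\ref{weyl}, we obtain isomorphisms
$$\Phi(j_*\CO_U)\simeq j_*(\CL^{-\crho}|_U),$$
compatible with shrinking $U$.

The algebra $\Fun(U)$ acts on the left side by functoriality, and on the right side by multiplication. These two actions agree on $U\cap Z_1$, by (c). They therefore agree on $U$, since $Z$ is integral. By (a), the
functors $\sG$ and $\sF^{-1}(-\otimes\CL^{-\crho})$ are now identified on all direct images from $U$, compatibly with shrinking $U$. Passing to \v Cech complexes completes the proof.
\end{proof}

\end{document}
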